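# The crossover from two-branch to effective-medium conductivity in two-dimensional metal-dielectric composites

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the random $RLC$ square lattice of size $n$ at the percolation threshold. Let $h$ be the ratio of the dielectric to the metallic bond conductivity, and $g_n$ the mean dc conductance of the sample in units of one metallic bond. We prove that the crossover to effective-medium behavior occurs at $|h|$ of order $g_n^2$, with no logarithmic or other unbounded correction. For $|h|\ll g_n^2$ the conductivity has two branches, whose positions we determine for every loss. At bounded quality factor, it converges to Bruggeman's value if and only if $|h|/g_n^2\to\infty$. The lowest plasmon frequency of the sample is of order $g_n$.

## 1 Introduction

Near the percolation threshold $p_c$, the ac response of a metal-dielectric film resembles that of neither component [1]. For the infinite square lattice at $p_c$, Bruggeman's approximation gives the geometric mean of the two conductivities, which is exact by Dykhne's duality [2]. Finite samples behave differently. Koss and Stroud, and Zeng et al. [3], found a Drude peak, which was attributed to the finite size.

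Zekri [4] studied smaller frequencies and losses numerically. He found that Bruggeman's value fails at low frequency, where the distribution of the real part of the conductivity splits into percolating and non-percolating branches. The scaling theory of Efros and Shklovskii and of Straley [5] predicts a crossover at $|h|\sim n^{-(s+t)/\nu}$, in terms of the usual critical exponents ([6], Eq. (2.46)). This prediction rests on a scaling hypothesis.

Two rigorous results come closest. Armstrong, Kuusi and Loher [7] showed, for general continuum media with real coefficients, that the homogenization length is at most some power of the contrast. They do not identify this length. Đanković, Markering, Miller and Yuan [8] treated $h=0$ on the triangular lattice and proved tightness and a scaling limit for the resistance of critical clusters. Their model has no current in the second phase.

In this paper we determine the homogenization length of the critical two-phase lattice up to constant factors, for real and complex $h$, and describe the conductivity on both sides of it. The main new step is a sharp bound on the lowest resonance, obtained by integrating along the metal-dielectric interfaces. We also need dc estimates of the type proved in [8], whose authors note that their tightness argument applies to the square lattice. We give a separate proof of these estimates for our model.

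## 2 Model description

The sample has sites $\{0,\dots,n\}\times\{1,\dots,n\}$, and its left and right columns are the electrodes. Each bond is independently metallic (*open*) or dielectric (*closed*) with probability $p_c=1/2$. With the frequency $\omega>0$ in plasmon units and loss $R\ge0$,
$$\sigma_m=(R+i\omega)^{-1},\qquad \sigma_d=i\omega,\qquad h=\sigma_d/\sigma_m=-\omega^2+iR\omega .$$
The loss angle is $\theta=\pi-\arg h=\arctan(R/\omega)$. We write the effective conductivity as $\sigma_n=\sigma_m y(h)$. Bruggeman's value is $\sigma_B=\sigma_m\sqrt h$.

The function $y$ has the standard expansion [1,6]
$$y(h)=G+w_0h+\sum_{j\ge1}\frac{w_jh}{h+\lambda_j},\qquad w_0\ge0,\quad w_j>0,\quad 0<\lambda_1<\lambda_2<\cdots. \tag{1}$$
Here $G$ is the dc conductance of the open bonds, and we put $g_n=\mathbb EG$. The $\sqrt{\lambda_j}$ are the resonance frequencies at $R=0$. From (1),
$$\operatorname{Re}\sigma_n=\operatorname{Re}\sigma_m\Big(G+|h|^2\sum_{j\ge1}\frac{w_j}{|h+\lambda_j|^2}\Big). \tag{2}$$

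A star denotes the dual sample, whose open bonds cross the closed bonds. Duality gives $y(h)y^*(h)=h$, also for rectangular samples. For the square sample, $y$ and $y^*$ have the same law. Exactly one of $G,G^*$ is positive, so $\mathbb P(G>0)=1/2$.

We use Duffin's principle [9]. For bond conductances $a_e\ge0$, the conductance between two sets is the minimum of $\sum a_e\ell_e^2$ over lengths $\ell_e\ge0$ that give every connecting path length at least 1. Such lengths are called *admissible*.

Distances are in the maximum norm, and $B_s(z)$ is the square of radius $s$ about $z$. We use the following facts about critical bond percolation.

**(P1)** Rectangles of fixed shape are crossed with probability bounded away from 0 and 1. An arm from scale $r$ to scale $s$ has probability at most $C(r/s)^c$. For fixed $\delta$, the number of bond-disjoint open paths of diameter at least $\delta r$ in $B_r$ has an exponential tail, uniformly in $r$ [10].

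**(P2)** The probability $\pi(r,s)$ of four alternating arms is quasi-multiplicative, and $\pi(r,s)\ge c(r/s)^{2-\kappa}$ for some $\kappa\in(0,1)$. The arms can be separated and extended into prescribed corridors at the cost of a constant factor. Three alternating arms in a half-plane have probability at most $C(r/s)^2$ [11].

**(P3)** The crossing probability of a polygon with two marked boundary arcs, scaled by $r$, changes arbitrarily little under a small enough displacement of its sides, uniformly for large $r$ [12].

**(P4)** Explore all interfaces in $B_{2s}(z)\setminus B_s(z)$ that start on the outer boundary. If some cross, the unexplored domain $F\supset B_s(z)$ is bounded by alternating open and dual-open paths, called *petals*. The bonds in $F$ remain independent. The probability that two petal endpoints are closer than $\delta_0s$ tends to 0 with $\delta_0$, uniformly for large $s$ [13].

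Paths are glued by Harris' inequality in its local form [11]. Events are positively correlated if they all increase in one set of bonds, all decrease in a second set, and share no other bonds.

## 3 Results and discussion

Write $X\approx a$ when $|X|/a$ and $a/|X|$ are bounded in probability as $n\to\infty$. Write $\asymp$ for deterministic equality up to constant factors. The frequency and the loss may depend on $n$.

**Theorem.** *Let $|h|\le1$ and $x=|h|/g_n^2$.*

*(a) The lowest resonance satisfies $\lambda_1\approx g_n^2$. Moreover, $\mathbb P(\lambda_1\le\varepsilon g_n^2)\le C_k\varepsilon^k$ for every $k$.*

*(b) Let $x\to0$, with any loss. On percolating samples, $\sigma_n/(G\sigma_m)\to1$ in probability and $G\approx g_n$. On the other samples, $\sigma_nG^*/\sigma_d\to1$ in probability and $G^*\approx g_n$. For $R>0$,*
$$\operatorname{Re}\sigma_n\approx\begin{cases}g_n\operatorname{Re}\sigma_m&\text{on percolating samples},\\ x^2g_n\operatorname{Re}\sigma_m&\text{on the others}.\end{cases}$$

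*(c) There are absolute constants $c,C>0$ such that, for $R>0$ and $x\ge1$,*
$$\mathbb E\left|\frac{\sigma_n-\sigma_B}{\sigma_n+\sigma_B}\right|\le Cx^{-c\theta}.$$

*(d) Suppose $\theta$ is bounded below. Then $\sigma_n/\sigma_B\to1$ in probability if and only if $x\to\infty$, and $\sigma_n/\sigma_B\approx1$ if and only if $\liminf x>0$. For $x\le1$, we have $\mathbb E\operatorname{Re}\sigma_n\asymp g_n\operatorname{Re}\sigma_m$.*

The proof also gives $c(s/r)^\kappa\le g_r/g_s\le C(s/r)^2$ for $s\ge r$. Hence the Drude peak, of height $g_n/R$, vanishes at least as a power of the size. It also follows that $x\to\infty$ exactly when $n/\xi\to\infty$, where
$$\xi=\min\{r:\ g_r^2\le|h|\}.$$
So $\xi$ is the homogenization length. The same proof covers real $h\in(0,1]$, with $\theta=\pi$.

This length diverges as $\omega\to0$ at any fixed loss. The condition $n>R^{-1/2}$ used in [4] therefore does not remove size effects at low frequency. By (b), the geometric mean of the two branch positions is smaller than their arithmetic mean by a factor of order $x$. This explains why the two averages computed in [4] separate.

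For orientation only, take the numerical estimate $g_n\sim n^{-0.98}$ [14] with unit prefactor. For $n=200$ and $R=10^{-3}$ it puts $x=1$ near $\omega=5\times10^{-3}$. Reference [4] finds one branch at $10^{-2}$ and two at $10^{-3}$.

We now prove the theorem.

### 3.1 The dc network

For a rectangle $S$, let $D(S)$ be the largest dc resistance in $S$ between two sites connected in $S$, or 1 if that is larger.

**Proposition.** *Fix $q\ge8/\kappa$. There are numbers $m_r\ge1$ such that*
$$c(s/r)^\kappa\le m_s/m_r\le C(s/r)^2\quad(s\ge r),\qquad \|D(S)\|_q\le Cm_r \tag{3}$$
*for rectangles $S$ with sides comparable to $r$. Moreover, $m_n$ times the dc conductance across $B_{2n}\setminus B_n$ is bounded in probability, uniformly in $n$.*

It suffices to define $m_r$ for dyadic $r\ge4$. For a square $S$ of side $r$, let $N(S)-1$ be the maximal number of bond-disjoint open paths in $S$ of diameter at least $r/4$. Put
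$$W(S)=N(S)D(S),\qquad m_r=\|W(S)\|_q .$$

An *$s$-cover* of a rectangle is a family of subsquares of side $s$, each meeting boundedly many others, such that every subset of diameter at most $s/2$ lies in one of them. Cutting a simple path into pieces of diameter $s/4$ shows that $D(S)\le\sum_BW(B)$, summed over an $s$-cover.

If $s\le r/16$, each path counted by $N(S)$ has a subpath of diameter $r/16$ that avoids $B$. The number of such disjoint subpaths is independent of $W(B)$. By (P1),
$$\|N(S)W(B)\|_q\le Cm_s,\qquad m_r\le C(r/s)^2m_s. \tag{4}$$

**Step 1: a recursion.** We choose, in this order, $L$ large, $\delta$ small, $M$ large, $\zeta$ small and $\eta$ small, all dyadic. Let $r$ exceed a constant $r_0$, and divide $S$ into cells of side $\eta r$.

A *strip* $Q=(T,I,I')$ consists of a union $T$ of at least three consecutive columns of cells, a cell $I$ in its first column, and a cell $I'$ in its last. Let $\mathcal R(Q)$ be the dc resistance between $I$ and $I'$ in $T$. Let $\varepsilon$ be $L^{-8q}/4$ divided by the number of strips. Define $\rho_r$ as the largest $\rho\ge1$ such that
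$$\mathbb P(\rho\le\mathcal R(Q)<\infty)\ge\varepsilon\quad\text{for some strip }Q.$$
Put $\rho_r=1$ if there is no such $\rho$, or if $r\le r_0$.

Call the horizontal extent of a path its *width*. The configuration is *good* if the following hold.

1. Every open path of width less than $3\delta r$ has diameter at most $r/(2L)$.
2. Fewer than $M$ bond-disjoint open paths have width at least $\delta r$.
3. Let $I$ be a cell and $H\supset I$ a half-plane bounded by a vertical side of $I$. There are not three alternating arms and a further disjoint open arm in $H$ from $I$ to distance $\zeta r/8$. If $\partial H$ has abscissa in $(\delta r/4)\mathbb Z$, there are not even three alternating arms.
4. Every strip has $\mathcal R(Q)\le\rho_r$ or $\mathcal R(Q)=\infty$.

Conditions 1 and 2 have high probability by (P1). By (P2) and Reimer's inequality, condition 3 fails with probability at most
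$$C\eta^{-2}(\eta/\zeta)^{2+c}+C(\delta\eta)^{-1}(\eta/\zeta)^2,$$
which tends to 0 with $\eta$. Whatever $\zeta$ is, we can thus arrange $\mathbb P(\text{bad})\le L^{-8q}$.

Let $W_L$ and $W_\zeta$ be the maxima of $W$ over an $(r/L)$-cover and a $\zeta r$-cover. We claim that a good configuration satisfies
$$\sqrt{D(S)}\le M\big(\sqrt{\rho_r}+2\sqrt{W_\zeta}\big)+2\sqrt{W_L}. \tag{5}$$

Take a simple open path. By condition 1 we may assume its width is at least $\delta r$. Cut it at its leftmost and rightmost sites. Each outer part now has one horizontal extreme at its cut end. If that part has width at least $\delta r$, cut it at its opposite extreme, and continue. This leaves two end parts of width less than $\delta r$. Between them lie pieces of width at least $\delta r$, running alternately right and left, each with its endpoints as its horizontal extremes.

If a piece backtracks by $\delta r$ or more, cut it at both ends of its largest backtrack. This gives three pieces of the same kind. By condition 2, the process stops with fewer than $M$ pieces.

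Next, start the first piece at its last visit to the first line it meets with abscissa in $(\delta r/4)\mathbb Z$. Shorten the last piece symmetrically. The enlarged end parts have width less than $3\delta r$, so each lies in a square of the $(r/L)$-cover.

Let $u$ be a potential with energy at most 1 on the open bonds of $S$. A piece with left end $z$ and right end $z'$ crosses a strip with $z\in I$ and $z'\in I'$. When an end lies on a vertical grid line, choose its cell on the side of the piece. By condition 4 and Duffin's principle, some open path in $T$ joins $a\in I$ to $a'\in I'$ with $|u(a)-u(a')|\le\sqrt{\rho_r}$.

Let $H\supset T$ be bounded by the left side of $I$. Then $a$ is connected to $z$ within the part of $S\cap H$ at distance at most $\zeta r/8$ from $I$. Otherwise their two arms would be separated by a dual arm. Either $z$ is a turning point, and supplies a second open arm in $H$, or it lies on one of the special lines. Both cases contradict condition 3.

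Thus $|u(a)-u(z)|\le\sqrt{W_\zeta}$, and likewise at $z'$. Summing along the path and maximizing over $u$ proves (5).

On the bad event we use $D(S)\le CW_L+CL^2W'$, where $W'$ is the maximum of $\min(W(B),W(B'))$ over disjoint squares of the $(r/L)$-cover. Independence gives $\|W'\|_{2q}\le CL^{2/q}m_{r/L}$. In Hölder's inequality, the factor $\mathbb P(\text{bad})^{1/(4q)}$ cancels $L^2$. Together with (4) and (5), this yields
$$m_r\le CM^2\rho_r+CM^2\zeta^{-2/q}m_{\zeta r}+CL^{2/q}m_{r/L},$$
with $C$ depending only on $q$.

Since $2/q\le\kappa/4$, we can choose $L$ and $\zeta$ so that the last two coefficients are at most $\zeta^{-\kappa/2}/4$ and $L^{\kappa/2}/4$. Induction on $r$ then gives
$$m_r\le C\max_{s\le r}(r/s)^{\kappa/2}\rho_s. \tag{6}$$
All these parameters are now fixed.

**Step 2: resistive boxes in series.** Suppose $\rho_r>1$, and let $Q$ attain it. A *box* is a square $b=B_{2r}(z)$ with $z\in r\mathbb Z^2$, and $b^+=B_{6r}(z)$. Call $b$ *resistive* if the dc resistance from $b$ to $\partial b^+$ is at least $\rho_r/2$.

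For a rectangle $U$, let $U^\tau$ be $U$ with a boundary layer of width $\tau r$ removed. By (P3), there is a fixed $\tau>0$ such that, with probability at least $\varepsilon/2$, we have $\mathcal R(Q)\ge\rho_r$ while $I^{2\tau}$ is connected to $(I')^{2\tau}$ in $T^{2\tau}$.

Place one copy of this event on each side of $b$, inside $b^+$. Require also:

- Open circuits in $I^\tau\setminus I^{2\tau}$, and likewise in the other three terminal cells.
- Open leads joining the left side of $b^+$, the first copy, $b$, the second copy and the right side of $b^+$ in series. Their corridors meet each $T$ only in its terminal cells.
- Two dual-open walls, one above and one below this chain. They follow the leads, run through $T\setminus T^\tau$ in each copy, and enclose $b$.
- Dual-open paths from $b$ to the top and bottom of $b^+$.

The resistance $\mathcal R(Q)$ does not depend on bonds inside the terminal cells, and it increases when other bonds are closed. So (P1) and the local Harris inequality give the whole event probability at least $c$.

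On this event, every open path from $b$ to $\partial b^+$ crosses one copy of $Q$, so $b$ is resistive. By (P2), the four arms extend to prescribed corridors at any scale $s\ge Cr$, with total probability at least $c\pi(r,s)$.

Apply this to order $(s/r)^2$ boxes with disjoint $b^+$ in a square of side $s$. Send the open arms to the left and right sides, and the dual arms to the top and bottom. The successful boxes are in series, as in Coniglio's bound by singly connected bonds [15]. Hence
$$m_s\ge c(s/r)^2\pi(r,s)\rho_r\ge c(s/r)^\kappa\rho_r\qquad(s\ge Cr). \tag{7}$$
If $\rho_r=1$, the bound $m_s\ge c(s/r)^\kappa$ follows by counting singly connected bonds.

By (7), the maximum in (6) is attained with $r/s$ bounded. Therefore
$$\text{for every }r\text{ there is }r'\in[r/C,r]\text{ with }\rho_{r'}\ge cm_r. \tag{8}$$
Now (4), (7) and (8) give the first part of (3) for large $s/r$. For bounded $s/r$, compare both scales with a common larger one. The second part of (3) follows by covering $S$.

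**Step 3: every crossing meets a resistive box.** Let $A=B_{2n}\setminus B_n$ and $A'=B_{1.6n}\setminus B_{1.4n}$. We may assume $n$ is large. By (P1) and Menger's theorem, for large $k$ it is very likely that some $k$ bonds of $A'$ meet every open crossing of $A$.

Take a dyadic $s_0\in[n/(20k),n/(10k)]$ and scales $s_i=2^{-7i}s_0$ for $1\le i\le J$, with $J$ large. By (8), choose $r\ll s_J$ such that $\rho_r\ge cm_r$ and $n/r$ is bounded in terms of $k$ and $J$.

A *$j$-cut* is a set of at most $k$ boxes with three properties:

- it meets every open crossing of $A$;
- at most $j$ of its boxes are not resistive;
- it lies within distance $(k+1-j)n/(10k)$ of $A'$.

Let $H_j$ be the event that a $j$-cut exists. Then $H_k$ has high probability. On $H_0$, the conductance of $A$ is at most $2k/\rho_r\le C(k,J)/m_n$. It therefore suffices to prove, for $1\le j\le k$,
$$\mathbb P(H_j\setminus H_{j-1})\le\frac{Ck}{J/2-k}+Ck^22^{-J}. \tag{9}$$
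We use a multivalued-map argument.

Consider pairs $(z,s)$, where $s$ is one of the $J$ scales and $z$ is the center of a dyadic square of side $s/2$. Call a pair *regular* if its petal endpoints in (P4), if any, are at least $\delta_0s$ apart. Each point determines one pair per scale, and the corresponding annuli are disjoint. There are at most $Ck^22^{14J}$ such sequences of pairs. For a small absolute $\delta_0$, a union bound shows that every point of $A$ has at least $J/2$ regular pairs, except with probability $Ck^22^{-J}$.

Call a regular pair *usable* if $H_{j-1}$ fails and some $j$-cut has both of the following properties. One of its non-resistive boxes lies in $B_{s/2}(z)$. Each of its boxes either lies in $B_{s/2}(z)$ or has $b^+$ outside $B_{4s}(z)$.

On $H_j\setminus H_{j-1}$, consider the pairs determined by the center of a non-resistive box of a $j$-cut. Each other box spoils at most one scale. Outside the exceptional event, at least $J/2-k$ pairs are therefore usable.

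Take a usable pair, with domain $F$, and let $\mathcal C$ be the set of outer boxes of the cut. Closing all bonds that touch the cut creates a dual circuit in $A$ around the origin. Since $H_{j-1}$ fails, $\mathcal C$ alone does not block all crossings. So both this circuit and an open crossing enter $B_s(z)$, and petals exist.

The excursions of the circuit outside $F$ join dual petals. At least one excursion, closed up through $F$, winds around the origin. Its end petals $P,P'$ are distinct, since otherwise $\mathcal C$ would block all crossings.

Now resample $F$. We claim that with probability at least $c$:

- all open petals are connected in $F$;
- two resistive boxes $b_1,b_2\subset B_s(z)$, at distance at least $s/2$, are each joined to both $P$ and $P'$ by dual-open paths in $F$.

Since the endpoints are separated, (P1) extends the boundedly many petals into disjoint corridors. Join the open petals on each side of $P,P'$. Connect these two groups through two fixed squares of side $s/10$, at distance $s/2$ from each other. Lead dual corridors from $P$ and $P'$ to the top and bottom of both squares.

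Count the pairs $(b_1,b_2)$, one box in the central part of each square, that realize the claim and have four arms to the boundaries of their squares. By Step 2, the count has mean at least $c\nu^2$, where $\nu=(s/r)^2\pi(r,s)$. It is at most the product of two independent counts of four-arm boxes. By (P2), each of these has second moment at most
$$C\nu\sum_{r\le d\le s,\ d\text{ dyadic}}(d/r)^2\pi(r,d)\le C\nu^2.$$
The second moment inequality proves the claim.

The new configuration has two properties, which together define an event $V(z,s)$.

(i) There are boxes $\mathcal C$ outside $B_{4s}(z)$, and boxes $b_1,b_2\subset B_s(z)$ at distance at least $s/2$, such that both sets $\mathcal C\cup\{b_i\}$ are $(j-1)$-cuts.

(ii) Every $(j-1)$-cut meets $B_{3s}(z)$.

To check (ii), suppose a $(j-1)$-cut avoids $B_{3s}(z)$. The resampling did not change which of its boxes are resistive. Any old crossing can be rerouted through the now connected open petals. So this set was already a $(j-1)$-cut, which is a contradiction. We conclude that $\mathbb P(V(z,s))\ge c\,\mathbb P((z,s)\text{ usable})$.

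At most $Ck$ of the events $V(z,s)$ occur in any configuration. Indeed, fix a $(j-1)$-cut. By (ii), each corresponding $B_{3s}(z)$ meets one of its boxes. Suppose $B_{3s}(z)$ and $B_{3s'}(z')$ meet the same box, with $s'<s$. Then $B_{3s'}(z')$ lies in $B_{4s}(z)$ and misses one of the two cuts in (i). This contradicts (ii) for $(z',s')$. Each box thus accounts for one scale and boundedly many centers.

The expected number of usable pairs is therefore at most $Ck$. This proves (9) and the proposition. ∎

### 3.2 The gap below the first resonance

Consider a rectangular sample with sides comparable to $n$, and put $\mu=\min(\lambda_1,\lambda_1^*)$. We prove
$$\|\mu^{-1/2}\|_{q/2}\le Cm_n. \tag{10}$$

At a pole $h=-\lambda$, Kirchhoff's equations have a real solution $u\ne0$ that vanishes on both electrodes. Its current is $\nabla u$ on open bonds and $-\lambda\nabla u$ on closed bonds. Summation by parts gives
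$$\mathcal E:=\sum_{\rm open}(\nabla u)^2=\lambda\sum_{\rm closed}(\nabla u)^2>0.$$
The current is the rotated gradient of a function $v$ on dual sites, constant on the top row and on the bottom row. The energy of $v$ on dual-open bonds is $\mathcal E^*=\lambda\mathcal E$.

Declare the bonds along the electrodes open, and those along the top and bottom dual rows dual-open. The interfaces are then loops and two arcs ending at corners. Each is a sequence $(z_i,f_i)$ of a site and an adjacent dual site. At each step, either $z_i$ moves along an open bond or $f_i$ moves along a dual-open bond.

For an interface segment $\gamma$, set
$$\mathcal I(\gamma)=\sum_i\big(v(f_i)-v(f_0)\big)\big(u(z_{i+1})-u(z_i)\big).$$
Each open bond of the network is followed once on each side, in opposite directions. The increments of $u$ sum to zero along a complete interface. Hence $\mathcal E=\big|\sum_\gamma\mathcal I(\gamma)\big|$, summed over complete interfaces.

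We estimate this sum by successive refinement, as in Young's integral [16]. If $\gamma$ is cut into $k_\gamma$ consecutive pieces $\gamma_i$, then
$$\Big|\mathcal I(\gamma)-\sum_i\mathcal I(\gamma_i)\Big|\le(k_\gamma-1)\operatorname{osc}_\gamma u\,\operatorname{osc}_\gamma v. \tag{11}$$
Start with complete interfaces at a dyadic level $s\asymp n$ exceeding the diameter of the sample. Cut each level-$s$ segment into maximal consecutive pieces whose sites have diameter at most $s/2$. All but the last piece have diameter $s/2$. At level 1, cut into single steps, for which $\mathcal I=0$.

Each level-$s$ segment lies in a square $B$ of a $4s$-cover; at the largest scales take $B$ to be the whole sample. Its sites are connected through open bonds and electrodes. Therefore $(\operatorname{osc}_\gamma u)^2\le9D(B)\mathcal E(B)$, where $\mathcal E(B)$ is the part of $\mathcal E$ in $B$.

Let $K(B)$ be the sum of $k_\gamma-1$ over the level-$s$ segments in $B$. For $s\ge2$, it is at most the number of their pieces of diameter $s/2$, and these use each bond at most twice. By Menger's theorem and (P1), $\|K(B)\|_q\le C$. Electrode bonds add only a bounded number to the cuts involved, and for bounded $s$ the estimate is trivial. The same bounds hold for $v$ on the dual sample.

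Cauchy–Schwarz in (11) now gives $\mathcal E\le X\sqrt{\mathcal E\mathcal E^*}$, where
$$X=C\sum_s\Big(\max_BK(B)D(B)+\max_BK^*(B)D^*(B)\Big).$$
Since $\mathcal E^*=\lambda\mathcal E$, we obtain $\lambda^{-1/2}\le X$. By Hölder's inequality and (3),
$$\|X\|_{q/2}\le C\sum_s(n/s)^{4/q}m_s\le Cm_n\sum_s(s/n)^{\kappa/2}\le Cm_n .$$
Applying this also to the dual sample proves (10).

### 3.3 The two-phase network at the crossover length

If $G=0$, then $y(h)/h=w_0+\sum w_j/(h+\lambda_j)$, which equals $1/G^*$ at $h=0$ by duality. If $G>0$, the same applies to $y^*=h/y$. For complex $|h|\le\mu/2$ and real $t>0$, it follows that
$$\begin{aligned}G=0:&\quad |G^*y(h)/h-1|\le2|h|/\mu,&& y(t)\le t/G^*,\\ G>0:&\quad |G/y(h)-1|\le2|h|/\mu,&& y(t)\le G(1+t/\mu).\end{aligned} \tag{12}$$

Fix $t\in(0,1]$. By (3), choose $\xi$ with $m_\xi\asymp t^{-1/2}$. Give open bonds conductance $a_e=t^{-1/2}$ and closed bonds $a_e=t^{1/2}$. The dual conductances $1/a_e$ have the same law.

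For rectangles of scale $\xi$, the conductance $y(t)/\sqrt t$ is bounded in probability, uniformly in $t$. This follows from (10), (12) and the proposition. Here we use that $1/G^*\le D^*$ when $G=0$, and that any crossing of the rectangle crosses one of boundedly many annuli.

A crossing of an annulus crosses one of four rectangles. Call $B_\xi(z)$, for $z\in\xi\mathbb Z^2$, *moderate* if its conductance to $\partial B_{2\xi}(z)$ is at most a large constant. These events have finite-range dependence and probability as close to 1 as we wish.

By Peierls' counting argument, except with probability $Ce^{-cs/\xi}$, every lattice path across $B_{2s}\setminus B_s$ meets at least $cs/\xi$ moderate squares whose doubles are disjoint and inside the annulus. Take the maximum of the optimal lengths of all moderate squares with doubles in the annulus, and divide it by $cs/\xi$. The result is admissible and has bounded energy. Thus
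$$\mathbb P\big(\text{conductance across }B_{2s}\setminus B_s>C\big)\le Ce^{-cs/\xi}. \tag{13}$$
The same holds for the dual network. For the square sample, (3) and (13) give
$$\mathbb P\big(y(t)>C\sqrt t\big)\le C\exp\big(-c(tm_n^2)^{1/4}\big). \tag{14}$$

The function $y$ is increasing and at most 1 on $[0,1]$. Integrating the tail given by (14) shows that $\mathbb Ey(t)\le C/m_n$ whenever $tm_n^2$ is bounded. Conversely, $G\ge1/D$ on percolating samples. Hence
$$g_n\asymp1/m_n,\qquad G\approx g_n\ \text{on percolating samples},\qquad \mathbb Ey(g_n^2)\le Cg_n. \tag{15}$$

Since $q$ can be arbitrarily large, (10) proves the tail bound in (a). Equations (12) and (15) prove (b), apart from the real parts.

### 3.4 Convergence to Bruggeman's value

Keep the conductances $a_e$. Let $u$ be the potential for unit voltage, and $Z=y(t)/\sqrt t$ its energy. Suppose $k=n/\xi$ is large, and take $s\asymp\xi\sqrt k$. Divide the bonds into $O(k)$ blocks, each contained in a square $B_s(z)$ with $z\in s\mathbb Z^2$.

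Consider the annuli $B_{2d}(z)\setminus B_d(z)$ for $d=s,2s,\dots$, with $d\le n/8$. By (13), all have bounded primal and dual conductance, except with probability $Ck^2e^{-c\sqrt k}$. Assume this holds. Let $E(z,d)$ be the energy in $B_d(z)$, put $\Delta=E(z,2d)-E(z,d)$, and let $o$ be the oscillation of $u$ on the part of the sample in $B_d(z)$.

By the maximum principle, the bonds straddling a generic level of $u$ form a dual path from top to bottom. For levels in the range of $u$ on $B_d(z)$, this path crosses the annulus. Let $\ell^*$ be the optimal dual lengths of the annulus. Integrating over the level gives
$$o\le\sum_e|\nabla u(e)|\,\ell^*_e\le C\sqrt\Delta .$$

Let $\ell$ be the optimal primal lengths of the annulus. Then $|\nabla u|\mathbf 1_{B_d(z)^c}+o\ell$ is admissible for the sample. Indeed, a path through $B_d(z)$ loses at most $o$ between its first and last visits, and regains $o$ in the annulus.

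These lengths vanish in $B_d(z)$. After any change of the bonds there, the new conductance $Z'$ therefore satisfies
$$Z'\le Z-E(z,d)+C\Delta. \tag{16}$$
Taking $Z'=Z$ gives $E(z,d)\le\frac{C}{C+1}E(z,2d)$, which is Widman's hole-filling argument [17]. Iteration yields $E(z,2s)\le Ck^{-c}Z$.

Let $f$ be $\log Z$ truncated to $[-1,1]$. By duality, $\mathbb Ef=0$. By (16), resampling the block at $z$ raises $f$ by at most $CE(z,2s)/Z$. Also $\sum_zE(z,2s)\le CZ$. The Efron–Stein inequality [18] gives
$$\mathbb Ef^2\le Ck^{-c}+Ck^3e^{-c\sqrt k}.$$
Put $\Phi(h)=(y(h)-\sqrt h)/(y(h)+\sqrt h)$. Since $|\Phi(t)|\le|f|$, equations (3) and (15) give
$$\mathbb E|\Phi(t)|\le C(t/g_n^2)^{-c}\qquad(0<t\le1). \tag{17}$$

By (1), $\arg y(h)$ lies between 0 and $\arg h$. So $\Phi$ is analytic and bounded by 1 in the plane cut along the negative axis.

Let $t=|h|$, and let $\alpha$ be the harmonic measure, seen from $h$, of an additional slit $[t/2,t]$. In the variable $\log(h/t)$, the domain is a fixed slit strip, and $h$ is at distance $\theta$ from its edge. Hence $\alpha\ge c\theta$. Subharmonicity of $\log|\Phi|$ and Jensen's inequality give
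$$\mathbb E|\Phi(h)|\le\Big(\sup_{t/2\le t'\le t}\mathbb E|\Phi(t')|\Big)^{\alpha}.$$
With (17), this proves (c).

### 3.5 Positions of the branches and sharpness

Put $t=\Lambda g_n^2$ with $\Lambda$ large and fixed, and let $n$ be large. By (15) and (17), with probability close to 1 we have $G,G^*\le\sqrt t/4$, and $y(t')/\sqrt{t'}\in[3/4,2]$ for $t'=t$ and $t'=100t$. On this event consider
$$\psi(t')=\frac{y(t')-G}{t'}=w_0+\sum_{j\ge1}\frac{w_j}{t'+\lambda_j}.$$
We have $\psi(t)\ge1/(2\sqrt t)$ and $\psi(100t)\le1/(5\sqrt t)$. But $\lambda_1\ge100t$ would imply $\psi(100t)\ge\psi(t)/2$. Thus $\lambda_1<100t$, which completes (a).

Let $\Sigma=\sum_{j\ge1}w_j/\lambda_j^2$. When $x\to0$, the sum in (2) equals $(1+o(1))\Sigma$ in probability.

On percolating samples, (12) gives $\Sigma\le y'(0)/\mu\le G/\mu^2$. So $|h|^2\Sigma$ is negligible beside $G$.

On the other samples, $\Sigma\le1/(\mu G^*)$. On the event above we also have
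$$t\Sigma\ge\psi(0)-\psi(t)\ge4/\sqrt t-2/\sqrt t .$$
Hence $\Sigma\approx g_n^{-3}$ and $|h|^2\Sigma\approx x^2g_n$. This completes (b).

For (d), put $\beta=\sin(\theta/2)$. We have $|h+\lambda|\ge\beta(|h|+\lambda)$, and all terms of (1) have arguments in $[0,\arg h]$. Therefore
$$\beta G\le|y(h)|\le\frac{y(|h|)}\beta,\qquad G\le\frac{\operatorname{Re}\sigma_n}{\operatorname{Re}\sigma_m}\le\frac{y(|h|)}{\beta^2}. \tag{18}$$
With (15), this gives the statement about the mean.

If $x$ is bounded below, (14), (18) and the monotonicity of $y$ show that $y(h)/\sqrt h$ is bounded in probability. Its inverse has the same law, so $\sigma_n/\sigma_B\approx1$. If $x\to0$ along a subsequence, (b) gives $\sigma_n/\sigma_B\approx x^{-1/2}$ on one branch and $\sigma_n/\sigma_B\approx x^{1/2}$ on the other.

It remains to exclude $\sigma_n/\sigma_B\to1$ when $x$ is bounded along a subsequence. Fix $k$, and take order $k$ disjoint horizontal bands of height $s\asymp n/k$. In each band choose $O(k)$ overlapping rectangles of scale $s$ whose horizontal and vertical crossings together join the electrodes.

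By (P1) and (3), each rectangle has dc conductance at least $c/m_s$ with probability at least $c$. These events are increasing, so they all occur with probability at least $c(k)>0$.

On that event, take any admissible $\ell$. Each rectangle has an open crossing of length at most $C\sqrt{m_s}\,\|\ell\|_{\rm rectangle}$, with the norm taken over open bonds. Joining these crossings gives $1\le Ckm_s\|\ell\|_{\rm band}^2$. Summing over the bands yields
$$G\ge c/m_s\ge ck^\kappa g_n .$$
For large fixed $k$, (18) then gives $|\sigma_n/\sigma_B|\ge2$ with probability at least $c(k)$. This completes the proof. ∎

## 4 Conclusion

We have shown that the two branches, the Drude peak and the onset of plasmon resonances in a critical sample share one scale, $\omega\sqrt{R^2+\omega^2}\asymp g_n^2$. Far below it, half of the samples respond as a metal and half as a capacitor, and their real conductivities differ by a factor of order $(|h|/g_n^2)^2$. Far above it, at bounded $\omega/R$, individual samples follow Bruggeman's formula with high probability.

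The results are restricted to $p=p_c$ and do not give the value of the exponent of $g_n$. The bound in (c) also weakens as $\omega/R\to\infty$, so the self-averaging length inside the resonance band for vanishing loss is not determined here.

## References

[1] J. P. Clerc, G. Giraud, J. M. Laugier and J. M. Luck, *Adv. Phys.* **39** (1990) 191.

[2] D. A. G. Bruggeman, *Ann. Phys. (Leipzig)* **24** (1935) 636; A. M. Dykhne, *Sov. Phys. JETP* **32** (1971) 63.

[3] R. S. Koss and D. Stroud, *Phys. Rev. B* **35** (1987) 9004; X. C. Zeng, P. M. Hui and D. Stroud, *Phys. Rev. B* **39** (1989) 1063.

[4] L. Zekri, *Frequency dependent effective conductivity of two-dimensional metal-dielectric composites*, arXiv:cond-mat/0412741.

[5] A. L. Efros and B. I. Shklovskii, *Phys. Status Solidi B* **76** (1976) 475; J. P. Straley, *J. Phys. C* **9** (1976) 783.

[6] Th. Jonckheere and J. M. Luck, *J. Phys. A* **31** (1998) 3687.

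[7] S. Armstrong, T. Kuusi and A. Loher, *Homogenization at a polynomial scale in high contrast*, arXiv:2609.27647.

[8] I. Đanković, M. Markering, J. Miller and Y. Yuan, *The scaling limit of random walk and the intrinsic metric on planar critical percolation*, arXiv:2604.14122.

[9] R. J. Duffin, *J. Math. Anal. Appl.* **5** (1962) 200.

[10] G. Grimmett, *Percolation*, 2nd ed. (Springer, 1999), Chapters 2 and 11.

[11] H. Kesten, *Commun. Math. Phys.* **109** (1987) 109; P. Nolin, *Electron. J. Probab.* **13** (2008) 1562; H. Duminil-Copin, I. Manolescu and V. Tassion, *Probab. Theory Relat. Fields* **181** (2021) 401.

[12] O. Schramm and S. Smirnov, *Ann. Probab.* **39** (2011) 1768, Appendix A.

[13] H. Duminil-Copin and I. Manolescu, *Forum Math. Pi* **10** (2022) e23, Section 3.1.

[14] P. Grassberger, *Physica A* **262** (1999) 251.

[15] A. Coniglio, *Phys. Rev. Lett.* **46** (1981) 250.

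[16] L. C. Young, *Acta Math.* **67** (1936) 251.

[17] K.-O. Widman, *Manuscripta Math.* **5** (1971) 299.

[18] B. Efron and C. Stein, *Ann. Statist.* **9** (1981) 586.
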